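\documentclass[a4paper,reqno,12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{conjecture}{Conjecture}[section]
\newtheorem{proposition}{Proposition}[section]
\theoremstyle{definition}
\newtheorem{remark}{Remark}[section]

\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Imag}{Im}
\newcommand{\M}{\mathcal{M}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\V}{\mathcal{V}}

\begin{document}

\title[]{Divisor sums and Wall's question on Fibonacci periods}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In 1960, D. D. Wall asked whether the Fibonacci sequence can have the same period modulo a prime $p$ as modulo $p^2$. No such prime has been found. Yet the existence of infinitely many primes for which the two periods \emph{differ} has been known only under unproved hypotheses, such as the $abc$ conjecture. We prove it unconditionally, and for a positive proportion of the primes: for all large $x$,
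$$\#\left\{p\leq x:\ p^2\nmid F_{p-\left(\frac5p\right)}\right\}\geq\frac{x}{120\log x}.$$
The proof reduces two twisted divisor sums, term by term, to modular forms of level $5$ modulo $p$. It then weighs the resulting divisibility of a determinant against its size.
\end{abstract}

\maketitle

\section{Introduction}

\noindent
In his 1960 paper, \emph{Fibonacci Series Modulo $m$}, D. D. Wall \cite{Wall} studied the period $k(m)$ of the Fibonacci numbers $F_n$ modulo $m$. He found that $k(p^2)=p\,k(p)$ for each prime he tested, and he left open whether this ever fails. Write $\chi(n)=\left(\frac n5\right)$, so that $\chi(p)=\left(\frac5p\right)$ for odd primes $p$. Every prime $p>5$ divides $F_{p-\chi(p)}$, and Wall's equality fails exactly when
\begin{equation}\label{WSS}
F_{p-\chi(p)}\equiv0\pmod{p^2}.
\end{equation}
Z.-H. Sun and Z.-W. Sun \cite{SunSun} tied this condition to the first case of Fermat's last theorem, and the primes obeying it are now called \emph{Wall--Sun--Sun primes}. Extensive searches, such as \cite{MR}, have not produced one.

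\smallskip
\noindent
Nevertheless, it has remained an open problem to show that infinitely many primes violate \eqref{WSS}. Silverman \cite{Silverman} deduced from the $abc$ conjecture that $2^{p-1}\not\equiv1\pmod{p^2}$ for infinitely many $p$. Under the $abc$ conjecture for number fields, his argument carries over to Fibonacci numbers \cite{Peng} and yields $\gg\log x$ primes up to $x$ \cite{AFV}. Further conditional results appear in \cite{FM}. Very recently there has been unconditional progress on neighboring questions. Matsusaka \cite{Matsusaka} proved that infinitely many $p$ fail to divide one of the Bernoulli numbers $B_{p-3},B_{p-5}$, and the preprint \cite{WW} shows that there are infinitely many non-Wolstenholme primes and infinitely many non-Wieferich primes to the base $2$. These are the closest results that we know. Their statements do not cover \eqref{WSS}, where the base is a quadratic unit.

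\smallskip
\noindent
In this paper we settle the Fibonacci problem. Namely (cf. Theorem \ref{main}), for all large $x$,
\begin{equation}\label{intro-main}
\#\left\{p\leq x:\ p^2\nmid F_{p-\chi(p)}\right\}\geq\frac{x}{120\log x}.
\end{equation}

\smallskip
\noindent
One step of our proof resembles the treatment of MacMahon's sums of divisors by Amdeberhan, Andrews and Tauraso \cite[Sections 6 and 8]{AAT}. They obtain congruences by placing a generating function in the ring of quasi-modular forms and then reducing divisor sums term by term, with Fermat's little theorem trading one exponent for another. We apply Fermat's little theorem to the exponent $-1$, that is, to
\begin{equation}\label{AB}
A=\sum_{n\geq1}\Big(\sum_{d\,\vert\,n}\frac{\chi(d)}d\Big)q^n,\qquad
B=\sum_{n\geq1}\Big(\sum_{d\,\vert\,n}\frac{\chi(n/d)}d\Big)q^n.
\end{equation}
Neither series is modular. However, since $d^{-1}\equiv d^{p-2}\pmod p$ for $d<p$, each begins like an Eisenstein series of weight $p-1$. As an illustration, take $p=7$ and compare
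$$A=q+\tfrac12q^2+\tfrac23q^3+\cdots\qquad\text{with}\qquad G_6=-\tfrac{67}5+q-31q^2-242q^3+\cdots.$$
The coefficients of $q,\dots,q^6$ agree modulo $7$. The only mismatch is the constant term $-\frac{67}5\equiv-\frac12\cdot\frac{F_8}7$, and in general this mismatch disappears exactly at the Wall--Sun--Sun primes. Each such prime therefore forces many congruences among series built from $A$ and $B$. We show that there is not enough room for nearly all primes to do so.

\smallskip
\noindent
Several ingredients are borrowed. The congruences for Eisenstein series belong to the theory of Serre \cite{Serre} and Swinnerton-Dyer \cite{SD}. Playing the size of a determinant against its arithmetic is familiar from irrationality proofs \cite{Zudilin,Fauzan}. Our estimate of the size is a determinant form of the bound of Bost and Charles \cite{BC}, with the refinement by several radii due to Calegari, Dimitrov and Tang \cite{CDT}. We give a direct proof of the version that we need.

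\smallskip
\noindent
Section 2 gathers facts on forms of level $5$, and Section 3 contains the congruences. In Section 4 we build a non-zero rational determinant. The next two sections estimate its divisibility and its size, and Section 7 compares the two. We close with some comments and a conjecture.

\section{A toolkit from level five}

\noindent
Let $q=e^{2\pi i\tau}$ with $\tau$ in the upper half-plane $\mathbb H$, and let $\theta=q\frac d{dq}$. If $\gamma\in SL_2(\mathbb R)$ has bottom row $(c,d)$, put $(f|_k\gamma)(\tau)=(c\tau+d)^{-k}f(\gamma\tau)$. We omit $k$ when it is the weight of $f$. Denote by $\Gamma$ the group generated by $\Gamma_0(5)$ and the Fricke involution
$$W=\frac1{\sqrt5}\begin{pmatrix}0&-1\\5&0\end{pmatrix}.$$
The facts recalled in this section are classical; see \cite{Miyake} for the general theory.

\smallskip
\noindent
For even $k\geq2$, the Eisenstein series
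$$G_k=\frac{L(1-k,\chi)}2+\sum_{n\geq1}\sum_{d\,\vert\,n}\chi(d)d^{k-1}q^n,\qquad
H_k=\sum_{n\geq1}\sum_{d\,\vert\,n}\chi(n/d)d^{k-1}q^n$$
are holomorphic forms of weight $k$ and character $\chi$ on $\Gamma_0(5)$, and
\begin{equation}\label{fricke}
G_k|W=5^{(k-1)/2}H_k.
\end{equation}
In weight $2$, Ramanujan's identities express them through Dedekind's eta function:
$$u:=-5G_2=\frac{\eta(\tau)^5}{\eta(5\tau)},\qquad v:=H_2=\frac{\eta(5\tau)^5}{\eta(\tau)}.$$
Comparing coefficients with \eqref{AB} gives
\begin{equation}\label{thetaAB}
\theta A=v,\qquad \theta B=\frac{1-u}5.
\end{equation}

\smallskip
\noindent
The quotient $u/v$ generates the field of modular functions for $\Gamma_0(5)$, and
$$T=\frac uv+125\,\frac vu=q^{-1}-6+134q+\cdots$$
generates the field $K=\mathbb C(T)$ of modular functions for $\Gamma$. The function $T$ is holomorphic on $\mathbb H$ and identifies $\Gamma\backslash\mathbb H$ with $\mathbb C$. The product $Q=uv$ is a form of weight $4$ for $\Gamma$ without zeros in $\mathbb H$. Set
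$$\omega=\theta T,\qquad E=\frac{\theta Q}Q=\frac{E_2(\tau)+5E_2(5\tau)}6,\qquad \partial_k=\theta-\frac k4E,$$
where $E_k$ is the Eisenstein series of level one with constant term $1$. The series $u,v,T,\omega,E$ all have integer coefficients. The modularity of $Q$ implies that
\begin{equation}\label{covariant}
\partial_k(f|_k\gamma)=(\partial_kf)|_{k+2}\gamma\qquad(\gamma\in\Gamma,\ k\in\mathbb Z)
\end{equation}
for every meromorphic function $f$ on $\mathbb H$, and that $\theta E-\frac14E^2$ is a form of weight $4$ for $\Gamma$. We write $\partial$ for $\partial_k$ acting on forms of weight $k$.

\smallskip
\noindent
The meromorphic forms of weight $2k$ for $\Gamma$ make up $K\omega^k$. Those of weight $2k$ and character $\chi$ on $\Gamma_0(5)$ make up $\N_{2k}=\omega^{k-1}(Ku\oplus Kv)$, because $u/v$ is quadratic over $K$. For $g\in\N_{2k}$ put $g^*=5^{-1/2}\,g|W$. This operation commutes with $\partial$ and with multiplication by forms for $\Gamma$, and \eqref{fricke} gives
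$$u^*=-5v,\qquad (25v)^*=-u.$$

\smallskip
\noindent
Finally, for even $k\geq0$, a sign $\varepsilon$ and an integer $s\geq0$, let $\M_k^{\varepsilon}(s)$ be the space of forms $f$ of weight $k$ and trivial character on $\Gamma_0(5)$ that are holomorphic on $\mathbb H$, satisfy $f|W=\varepsilon f$, and have order at least $-s$ in $q$. A series is called \emph{$p$-integral} if its coefficients lie in $\mathbb Z_{(p)}$.

\begin{lemma}\label{dim}
The reductions modulo $p$ of the $p$-integral elements of $\M_k^{\varepsilon}(s)$ span a space of dimension at most $s+\frac k4+1$.
\end{lemma}
\begin{proof}
A non-zero element has the same order at the two cusps of $\Gamma_0(5)$. By the valence formula its orders total $\frac k2$, so its order in $q$ is at most $\frac k4$. Hence $\dim\M_k^{\varepsilon}(s)\leq s+\frac k4+1$. Any larger family of $p$-integral elements is linearly dependent over $\mathbb Q$, and such a relation can be scaled to be non-trivial modulo $p$.
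\end{proof}

\section{Congruences for two divisor sums}

\noindent
We first identify the constant term of $G_{p-1}$. The result is known, and we recall how it follows from Leopoldt's formula. Put $\rho=\frac{1+\sqrt5}2$ and $\bar\rho=-1/\rho$.

\begin{lemma}\label{constant}
For each prime $p\geq7$, we have
$$L(2-p,\chi)\equiv\chi(p)\,\frac{F_{p-\chi(p)}}p\pmod p.$$
\end{lemma}
\begin{proof}
By \cite[Theorem 5.11, Corollary 5.13, Theorem 5.18]{Washington}, the values of the $p$-adic $L$-function $L_p(s,\chi)$ at the integers lie in $\mathbb Z_p$ and are congruent to each other modulo $p$. Moreover,
$$L_p(2-p,\chi)=(1-\chi(p)p^{p-2})L(2-p,\chi),\qquad L_p(1,\chi)=\Big(1-\frac{\chi(p)}p\Big)\frac{2\log_p\rho}{\sqrt5}.$$
Let $n=p-\chi(p)$, so that $\rho^n\equiv\bar\rho^{\,n}\equiv\chi(p)\pmod p$. Binet's formula reads $(\rho/\bar\rho)^n=1+\sqrt5F_n/\bar\rho^{\,n}$. Taking logarithms,
\begin{equation}\label{logrho}
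2n\log_p\rho\equiv\sqrt5\,\chi(p)F_n\pmod{p^2}.
\end{equation}
Since $1-\chi(p)/p=n/p$, the assertion follows.
\end{proof}

\noindent
For a function $X$, write $\widehat X=4\partial_{-1}X=4\theta X+EX$. In particular $\widehat1=E$. The rest of the paper revolves around the six series
\begin{align*}
f_1&=\omega^2, & f_2&=\omega E,\\
f_3&=\omega\,(uA-5vB), & f_4&=u\widehat A-5v\widehat B,\\
f_5&=\omega\,(25vA-uB), & f_6&=25v\widehat A-u\widehat B.
\end{align*}
The last four are $\omega(gA+g^*B)$ and $g\widehat A+g^*\widehat B$, for $g=u$ and $g=25v$. All six are holomorphic for $0<|q|<1$ and have order at least $-2$ at $q=0$.

\begin{proposition}\label{cong}
Let $p\geq7$ be a prime and $\varepsilon=\chi(p)$.

\smallskip
\noindent
(i) Both $\omega$ and $E$ are congruent modulo $p$ to $p$-integral elements of $\M_{p+1}^{\varepsilon}(1)$.

\noindent
(ii) If $p$ is a Wall--Sun--Sun prime, then there are $p$-integral $\tilde f_1,\dots,\tilde f_6\in\M_{p+3}^{\varepsilon}(2)$ such that the coefficients of $q^n$ in $f_i$ and $\tilde f_i$ are congruent modulo $p$ for all $n<p-1$.
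\end{proposition}
\begin{proof}
(i) By the von Staudt--Clausen theorem, $E_{p-1}\equiv1\pmod p$. By Euler's criterion, $E_{p-1}|W=5^{(p-1)/2}E_{p-1}(5\tau)\equiv\varepsilon$. Therefore
$$h:=\tfrac12\left(E_{p-1}+\varepsilon E_{p-1}|W\right)\in\M_{p-1}^{\varepsilon}(0)\qquad\text{satisfies}\qquad h\equiv1\pmod p.$$
Since $\partial_{p-1}\equiv\partial_{-1}\pmod p$, we obtain $\omega\equiv\omega h$ and $E\equiv4\,\partial h$.

\smallskip
\noindent
(ii) Take $\tilde f_1=\omega^2h$ and $\tilde f_2=4\omega\,\partial h$. Abbreviate $G=G_{p-1}$ and $H=H_{p-1}$. By Lemma \ref{constant}, the constant term of $G$ vanishes modulo $p$. Fermat's little theorem, applied to each divisor, now shows that
$$A\equiv G,\qquad B\equiv H,\qquad \widehat A\equiv4\,\partial G,\qquad \widehat B\equiv4\,\partial H\pmod p$$
in all coefficients of $q^n$ with $n<p$. For $g\in\{u,25v\}$, equations \eqref{fricke} and \eqref{covariant} give
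\begin{align*}
gG+\varepsilon(gG)|W&=gG+\varepsilon5^{(p-1)/2}g^*H\equiv gG+g^*H,\\
g\,\partial G+\varepsilon(g\,\partial G)|W&=g\,\partial G+\varepsilon5^{(p-1)/2}g^*\partial H\equiv g\,\partial G+g^*\partial H.
\end{align*}
The left-hand sides lie in $\M_{p+1}^{\varepsilon}(0)$ and $\M_{p+3}^{\varepsilon}(0)$, respectively. Multiplying the first by $\omega$ and the second by $4$ produces the remaining four forms.
\end{proof}

\section{A determinant that does not vanish}

\noindent
In characteristic zero the six series are far from modular, as we now show. Let $\V=Kf_1+\cdots+Kf_6$. Its elements are the sums
\begin{equation}\label{general}
\Lambda_0[1]+\Lambda_1[A]+\Lambda_2[B],
\end{equation}
where the operators $\Lambda_i$ have the shape
$$\Lambda_0[X]=aX+b\widehat X,\qquad \Lambda_1[X]=g_4X+g_2\widehat X,\qquad \Lambda_2[X]=g_4^*X+g_2^*\widehat X,$$
with $a\in K\omega^2$, $b\in K\omega$, $g_4\in\N_4$ and $g_2\in\N_2$.

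\begin{lemma}\label{indep}
The series $f_1,\dots,f_6$ are linearly independent over $K$.
\end{lemma}
\begin{proof}
Suppose that \eqref{general} vanishes. We must show that $a=b=g_4=g_2=0$. Let $\gamma_n=\left(\begin{smallmatrix}1&0\\5n&1\end{smallmatrix}\right)$ with $n\in\mathbb Z$. By \eqref{covariant}, each operator satisfies $\Lambda_i[X]|_3\gamma_n=\Lambda_i[X|_{-1}\gamma_n]$. Hence
\begin{equation}\label{translated}
\Lambda_0[1|_{-1}\gamma_n]+\Lambda_1[A|_{-1}\gamma_n]+\Lambda_2[B|_{-1}\gamma_n]=0.
\end{equation}
Conjugation by $W$ turns $\gamma_n$ into translation by $-n$. Thus $\int_{\tau}^{\gamma_n\tau}g(\tau')\,d\tau'$ equals $-n$ times the constant term of $g|W$, for $g=u$ and $g=v$. This constant term is $0$ for $u$ and $-5^{-3/2}$ for $v$. Integrating \eqref{thetaAB}, we find with $\alpha=2\pi i\,5^{-3/2}$ that
\begin{gather*}
1|_{-1}\gamma_n=5n\tau+1,\qquad A|_{-1}\gamma_n=(5n\tau+1)(A+n\alpha),\\
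B|_{-1}\gamma_n=(5n\tau+1)B-2\pi i\,n\tau^2.
\end{gather*}
So \eqref{translated} is a polynomial identity in $n$, and its coefficient of $n^2$ gives $\Lambda_1[\tau]=0$. Now
$$\Lambda_1[\tau]=\tau\,(g_4+g_2E)+\frac{2}{\pi i}\,g_2,$$
while $g_4,g_2,E$ have period $1$. It follows that $g_2=g_4=0$, whence $\Lambda_1=\Lambda_2=0$. The coefficient of $n$ then gives $\Lambda_0[\tau]=0$, and $a=b=0$ for the same reason.
\end{proof}

\begin{lemma}\label{closed}
We have $\partial_3\V\subset\omega\V$.
\end{lemma}
\begin{proof}
For forms $g_4,g_2$ of weights $4,2$ and any function $X$, direct differentiation yields
\begin{align*}
\partial_3(g_4X)&=(\partial g_4)X+\tfrac14g_4\widehat X,\\
\partial_3(g_2\widehat X)&=(\partial g_2)\widehat X+\left(\theta E-\tfrac14E^2\right)g_2X+4g_2\,\theta^2X.
\end{align*}
Apply these rules to the three parts of \eqref{general}. The result is an element of $\omega\V$ plus $4(g_2\theta^2A+g_2^*\theta^2B)$. By \eqref{thetaAB}, we have $\theta^2A=\partial v+\frac12Ev$ and $\theta^2B=5(\partial v^*+\frac12Ev^*)$. Therefore
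$$g_2\theta^2A+g_2^*\theta^2B=\big(g_2\partial v+(g_2\partial v)|W\big)+\tfrac12E\,\big(g_2v+(g_2v)|W\big).$$
This lies in $K\omega^3+K\omega^2E=\omega(Kf_1+Kf_2)$, as required.
\end{proof}

\noindent
Next we need Shidlovskii's lemma \cite[Chapter 3]{Shidlovskii}, see also \cite{BB}, in the following form. \emph{Let $Y_1,\dots,Y_m$ be convergent power series in $z$, linearly independent over $\mathbb C(z)$, whose $\mathbb C(z)$-span is closed under $d/dz$. Then there is a constant $C$ such that $\sum P_iY_i$ vanishes at $z=0$ to order at most $mD+C$, whenever the $P_i$ are polynomials of degree less than $D$, not all zero.}

\smallskip
\noindent
Let $D$ be a large integer and $N=6D$. From now on, $O(1)$ denotes a quantity bounded independently of $D$ and of any prime. List the series
$$T^jf_i\qquad(0\leq j<D,\ 1\leq i\leq6)$$
as $\phi_1,\dots,\phi_N$. By Lemma \ref{indep}, their complex span has dimension $N$. Its non-zero elements therefore have exactly $N$ different orders $n_1<\cdots<n_N$ in $q$. Define
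$$\Delta_D=\det\big([q^{n_k}]\phi_l\big)_{1\leq k,l\leq N},$$
where $[q^n]$ extracts the coefficient of $q^n$ and $k$ indexes the rows.

\begin{proposition}\label{orders}
The number $\Delta_D$ is rational and non-zero, and $n_k=k-D+O(1)$ uniformly in $k$.
\end{proposition}
\begin{proof}
A non-zero element of the span has a non-zero coefficient at some $n_k$. Hence $\Delta_D\neq0$, and rationality is clear.

\smallskip
\noindent
Put $z=1/T$ and $Y_i=z^2(TQ)^{-3/4}f_i$. As $TQ=1+O(q)$, these are convergent power series in $z$. They are independent by Lemma \ref{indep}. Their span is closed under differentiation by Lemma \ref{closed}, since $\frac d{dT}(Q^{-3/4}f)=Q^{-3/4}\omega^{-1}\partial_3f$. Writing $T^j=T^{D-1}z^{D-1-j}$, Shidlovskii's lemma gives $n_N\leq5D+O(1)$. On the other hand $n_1\geq-D-1$. The $n_k$ are thus $6D$ distinct integers in an interval of length $6D+O(1)$, which proves the last claim.
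\end{proof}

\section{Divisibility of the determinant}

\noindent
The denominators of $[q^m]A$ and $[q^m]B$ divide $m$. The entry $[q^n]\,T^jf_i$ is an integer combination of $1$ and of such coefficients with $m\leq n+D$. For the rows of our matrix, $m\leq7D$ once $D$ is large. Consequently,
\begin{equation}\label{easy}
\sum_{p\leq\sqrt{7D}}\ord_p(\Delta_D)\log p\geq-o(D^2),\qquad \ord_p(\Delta_D)\geq0\quad\text{for }p>7D.
\end{equation}
Indeed, each prime in the first sum contributes at least $-N\log(7D)$. In the remainder of this section we assume $p>\sqrt{7D}$, so that every entry has $p$-adic order at least $-1$.

\smallskip
\noindent
We begin with a statement about the columns, valid for all such primes.

\begin{lemma}\label{columns}
After multiplying the matrix on the right by a suitable element of $GL_N(\mathbb Z_{(p)})$, at most $2D+\frac p2+O(1)$ columns fail to be $p$-integral, and at least $D-\frac p4-O(1)$ columns are divisible by $p$.
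\end{lemma}
\begin{proof}
Consider the linear map $(a,b)\mapsto a(T)\omega+b(T)E$ on pairs of polynomials over $\mathbb F_p$ of degree less than $D$. By Proposition \ref{cong}(i) and Lemma \ref{dim}, its image has dimension at most $D+\frac p4+2$. So its kernel has dimension $\kappa\geq D-\frac p4-2$. Lift a basis of $\mathbb F_p^{2D}$, beginning with a basis of the kernel, to a basis of $\mathbb Z_{(p)}^{2D}$. Make this change of basis in each of the three blocks of columns belonging to $(f_1,f_2)$, $(f_3,f_4)$ and $(f_5,f_6)$.

\smallskip
\noindent
The new columns of the first block come from the $p$-integral series $\omega(a\omega+bE)$, and $\kappa$ of them are divisible by $p$. Those of the other two blocks come from
$$(a\omega+bE)(gA+g^*B)+4b\,(g\,\theta A+g^*\theta B),\qquad g\in\{u,25v\}.$$
Here $\theta A$ and $\theta B$ have integer coefficients. The column is therefore $p$-integral whenever $a\omega+bE\equiv0\pmod p$. This leaves at most $2(2D-\kappa)$ exceptions.
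\end{proof}

\noindent
The Wall--Sun--Sun condition enters through the rows. Call the $k$-th row \emph{early} if $n_k<p-D$.

\begin{lemma}\label{rows}
There are $\min(p,6D)+O(1)$ early rows, and they are $p$-integral. If $p$ is a Wall--Sun--Sun prime, then their rank modulo $p$ is at most $D+\frac p4+3$.
\end{lemma}
\begin{proof}
The count follows from Proposition \ref{orders}. An early row involves only coefficients of $A$ and $B$ of index less than $p$, so it is $p$-integral. By Proposition \ref{cong}(ii), the series $T^jf_i$ agrees modulo $p$ with $T^j\tilde f_i\in\M_{p+3}^{\varepsilon}(D+1)$ in all early rows. Now apply Lemma \ref{dim}.
\end{proof}

\noindent
To combine the two lemmas, introduce the piecewise linear function
$$\nu(t)=\begin{cases}
-1-\frac34t,& 0\leq t\leq2,\\
\frac14t-3,& 2<t\leq\frac83,\\
\frac74t-7,& \frac83<t\leq6,\\
5-\frac14t,& 6<t\leq20.
\end{cases}$$
Its integral is
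\begin{equation}\label{integral}
\int_0^{20}\nu(t)\,dt=-\frac72-\frac{29}{18}+\frac{35}{18}+\frac{49}2=\frac{64}3.
\end{equation}

\begin{proposition}\label{arith}
Let $\sqrt{7D}<p\leq20D$. If $p$ is a Wall--Sun--Sun prime, then
$$\ord_p(\Delta_D)\geq D\,\nu(p/D)-O(1).$$
For every other prime in this range, the same holds after subtracting $\frac72D$ from the right-hand side.
\end{proposition}
\begin{proof}
We make the matrix $p$-integral in one of two ways.

\smallskip
\noindent
(a) Apply Lemma \ref{columns} and multiply the non-integral columns by $p$. This raises the order of the determinant by at most $2D+\frac p2+O(1)$.

\smallskip
\noindent
(b) Multiply all rows that are not early by $p$. This raises the order by at most $\max(6D-p,0)+O(1)$.

\smallskip
\noindent
If $p\leq2D$, use (a) together with the columns that are divisible by $p$. For every such prime,
$$\ord_p(\Delta_D)\geq\Big(D-\frac p4\Big)-\Big(2D+\frac p2\Big)-O(1)=-D-\frac{3p}4-O(1).$$
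If $2D<p\leq\frac83D$ use (a), and if $p>\frac83D$ use (b). Neither procedure increases the rank of the early rows modulo $p$. So for a Wall--Sun--Sun prime, Lemma \ref{rows} shows that the resulting $p$-integral determinant has order at least $r-O(1)$, where
$$r=\min(p,6D)-D-\frac p4.$$
Subtracting the cost of (a) or (b) from $r$ gives $D\,\nu(p/D)$ in each of the three ranges. For other primes we merely lose the term $r$, which is at most $\frac72D$.
\end{proof}

\section{The size of the determinant}

\noindent
Put $S(z)=\arccos z-z\sqrt{1-z^2}$ for $0\leq z\leq1$, and $S(z)=0$ for $z>1$. With $\varphi$ denoting Euler's function, define for $y>0$ the finite sum
$$\Omega(y)=\sum_{\substack{k\geq1\\5\nmid k}}\frac{\varphi(k)}{k^2}\,S(ky)+\sum_{k\geq1}\frac{\varphi(5k)}{5k^2}\,S(\sqrt5\,ky).$$
This function measures how much the images under $T$ of two horizontal lines overlap.

\begin{lemma}\label{mean}
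For $y,y'>0$, the mean value
$$J(y,y')=\int_0^1\!\!\int_0^1\log\Big|T\Big(\xi+\frac{iy}{\sqrt5}\Big)-T\Big(\xi'+\frac{iy'}{\sqrt5}\Big)\Big|\,d\xi\,d\xi'$$
equals $\frac{2\pi}{\sqrt5}\max(y,y')+\frac{4\pi}5\,\Omega(\sqrt{yy'})$.
\end{lemma}
\begin{proof}
Write $b=y/\sqrt5$ and $b'=y'/\sqrt5$, and fix a point $\tau=\xi+ib$ that is not elliptic. Let $\Gamma_\infty\subset\Gamma$ be the stabilizer of $\infty$. As a function of $q'=e^{2\pi i\tau'}$, the product $q'(T(\tau')-T(\tau))$ is holomorphic in the unit disc and equals $1$ at the origin. Its zeros are simple and lie at the points $e^{2\pi i\gamma\tau}$ with $\gamma\in\Gamma_\infty\backslash\Gamma$. Jensen's formula gives
$$\int_0^1\log|T(\xi'+ib')-T(\tau)|\,d\xi'=2\pi b'+2\pi\sum_{\gamma\in\Gamma_\infty\backslash\Gamma}(\Imag\gamma\tau-b')_+,$$
where $t_+=\max(t,0)$. The trivial coset combines with $2\pi b'$ to give $2\pi\max(b,b')$.

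\smallskip
\noindent
The other cosets correspond to the bottom rows $(c,d)$ with $c>0$. These are $(5k,m)$ with $\gcd(5k,m)=1$, and $(\sqrt5k,\sqrt5m)$ with $\gcd(k,5m)=1$. Thus $d/c$ takes $\varphi(5k)$ values modulo $1$ when $c=5k$, and $\varphi(k)$ values when $c=\sqrt5k$ with $5\nmid k$. Upon integrating over $\xi$, each such class contributes
$$2\pi\int_{-\infty}^{\infty}\Big(\frac b{c^2(\xi^2+b^2)}-b'\Big)_+d\xi=\frac{4\pi}{c^2}\,S\big(c\sqrt{bb'}\big).$$
To see the equality when $c\sqrt{bb'}=\cos\beta<1$, note that the integrand is positive exactly for $|\xi|<b\tan\beta$, and that the integral is $2\beta/c^2-2bb'\tan\beta$. Summing over $c$ completes the proof.
\end{proof}

\begin{proposition}\label{size}
For every positive, non-increasing step function $y(t)$ on $[0,1]$,
$$\limsup_{D\to\infty}\frac{\log|\Delta_D|}{D^2}\leq12\sqrt5\,\pi\int_0^1t\,y(t)\,dt+\frac{12\pi}5\int_0^1\!\!\int_0^1\Omega\big(\sqrt{y(t)y(t')}\big)\,dt\,dt'.$$
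\end{proposition}
\begin{proof}
Let $y_k=y(k/N)$, and let $q_1,\dots,q_N$ run independently and uniformly over the circles $|q_k|=\exp(-2\pi y_k/\sqrt5)$. Denote averages by $\mathbb E$, and put $\Phi=\det(\phi_l(q_k))_{k,l}$.

\smallskip
\noindent
The span of the $\phi_l$ has a basis $\psi_k=q^{n_k}+O(q^{n_k+1})$. The matrix $([q^{n_k}]\psi_l)$ is unitriangular, so $\Phi=\Delta_D\Phi_1$, where $\Phi_k=\det(\psi_l(q_j))_{j,l\geq k}$ and $\Phi_{N+1}=1$. As a function of $q_k$, the quotient $\Phi_k/q_k^{n_k}$ is holomorphic in the unit disc, with value $\Phi_{k+1}$ at the origin. Applying Jensen's inequality to one variable after another, we get
\begin{equation}\label{jensen}
\log|\Delta_D|\leq\frac{2\pi}{\sqrt5}\sum_{k=1}^Nn_ky_k+\mathbb E\log|\Phi|.
\end{equation}

\smallskip
\noindent
Next, expand $\Phi$ by Laplace's rule along the six blocks of columns, and let $T_k$ be the value of $T$ at $q_k$. There are at most $6^N$ terms, one for each partition of $\{1,\dots,N\}$ into sets $I_1,\dots,I_6$ of size $D$. Up to sign, the term is
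$$\prod_{i=1}^6\Big(\prod_{k\in I_i}f_i(q_k)\prod_{\substack{k,l\in I_i\\k<l}}(T_l-T_k)\Big).$$
The $f_i$ are bounded on our finitely many circles, so only the Vandermonde products matter.

\smallskip
\noindent
Fix $\delta>0$ and let $\ell_\delta(z)=\frac12\log(|z|^2+\delta^2)$, which exceeds $\log|z|$. For finitely supported real measures on $\mathbb C$, put $\langle\mu,\mu'\rangle=\iint\ell_\delta(z-z')\,d\mu(z)\,d\mu'(z')$. We have
$$2\ell_\delta(z)=\int_0^\infty\big(e^{-s}-e^{-s\delta^2}e^{-s|z|^2}\big)\frac{ds}s,$$
and the Gaussian kernel is positive definite. Hence $\langle\mu,\mu\rangle\leq0$ whenever $\mu$ has total mass zero. Let $\mu_i$ place a unit mass at $T_k$ for each $k\in I_i$, and let $\bar\mu=\frac16\sum_i\mu_i$. Each $\mu_i-\bar\mu$ has total mass zero, so
$$\sum_{i=1}^6\langle\mu_i,\mu_i\rangle=6\langle\bar\mu,\bar\mu\rangle+\sum_{i=1}^6\langle\mu_i-\bar\mu,\mu_i-\bar\mu\rangle\leq\frac16\sum_{k,l=1}^N\ell_\delta(T_k-T_l).$$
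The right-hand side does not depend on the partition. The diagonal terms contribute $O_\delta(D)$, and we conclude that
\begin{equation}\label{energy}
\mathbb E\log|\Phi|\leq\frac1{12}\sum_{k,l=1}^NJ_\delta(y_k,y_l)+O_\delta(D),
\end{equation}
where $J_\delta$ is defined like $J$, with $\ell_\delta$ in place of $\log|\cdot|$.

\smallskip
\noindent
Insert \eqref{energy} and $n_k=k-D+O(1)$ into \eqref{jensen}. Divide by $D^2$, let $D\to\infty$, and then let $\delta\to0$, using monotone convergence. The upper limit is at most
$$\frac{2\pi}{\sqrt5}\cdot6\int_0^1(6t-1)\,y(t)\,dt+3\int_0^1\!\!\int_0^1J(y(t),y(t'))\,dt\,dt'.$$
Because $y$ is non-increasing, $\iint\max(y(t),y(t'))\,dt\,dt'=2\int(1-t)\,y(t)\,dt$. Lemma \ref{mean} now turns this expression into the stated bound.
\end{proof}

\begin{corollary}\label{numeric}
For all large $D$, we have $\log|\Delta_D|\leq20.74\,D^2$.
\end{corollary}
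\begin{proof}
Let $y(t)$ take the values $\frac85,\frac45,\frac25,\frac15$ on consecutive intervals of lengths $\frac1{15},\frac2{15},\frac4{15},\frac8{15}$. Then
$$\int_0^1t\,y(t)\,dt=\frac{8\cdot1+4\cdot8+2\cdot40+1\cdot176}{2250}=\frac{296}{2250}.$$
The mean $\sqrt{y(t)y(t')}$ equals $2^{s/2}/5$ on a set of measure $w_s/225$, where
$$(w_0,\dots,w_6)=(64,64,48,32,12,4,1).$$
For $y\geq\frac15$, only six terms of $\Omega$ can be non-zero:
$$\Omega(y)=S(y)+\tfrac14S(2y)+\tfrac45S(\sqrt5y)+\tfrac29S(3y)+\tfrac18S(4y)+\tfrac15S(2\sqrt5y).$$
They all vanish for $s\geq5$. The remaining values, rounded upward, are as follows.
$$\begin{array}{c|cccccc|c}
y&S(y)&S(2y)&S(\sqrt5y)&S(3y)&S(4y)&S(2\sqrt5y)&\Omega(y)\\ \hline
1/5&1.1735&0.7927&0.7072&0.4473&0.1636&0.0637&2.071\\
\sqrt2/5&1.0128&0.5031&0.3962&0.1087&0&0&1.480\\
2/5&0.7927&0.1636&0.0637&0&0&0&0.885\\
2\sqrt2/5&0.5031&0&0&0&0&0&0.504\\
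4/5&0.1636&0&0&0&0&0&0.164
\end{array}$$
Weighting the last column by $w_0,\dots,w_4$ gives $287.84$. The bound of Proposition \ref{size} is therefore at most
$$12\sqrt5\,\pi\cdot\frac{296}{2250}+\frac{12\pi}5\cdot\frac{287.84}{225}<11.090+9.646<20.74.\qedhere$$
\end{proof}

\section{Counting the primes}

\noindent
Everything is now in place for \eqref{intro-main}. The proof rests on the inequality $\frac{64}3>20.74$.

\begin{theorem}\label{main}
For all sufficiently large $x$, at least $\dfrac{x}{120\log x}$ primes $p\leq x$ satisfy
$$F_{p-\chi(p)}\not\equiv0\pmod{p^2}.$$
In particular, infinitely many primes are not Wall--Sun--Sun primes.
\end{theorem}
\begin{proof}
Let $\vartheta(x)$ be the sum of $\log p$ over the primes $7\leq p\leq x$ that are not Wall--Sun--Sun primes. By Proposition \ref{orders}, $\Delta_D$ is a non-zero rational number, so $\log|\Delta_D|=\sum_p\ord_p(\Delta_D)\log p$. From \eqref{easy} and Proposition \ref{arith} we obtain
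$$\log|\Delta_D|\geq D\sum_{p\leq20D}\nu(p/D)\log p-\frac72D\,\vartheta(20D)-o(D^2).$$
Here we used that the errors $O(1)$ add up to $O(D)$, and that the primes $p\leq\sqrt{7D}$ contribute $O(\sqrt D)$ to the displayed sum. By the prime number theorem and \eqref{integral}, that sum is $\frac{64}3D+o(D)$. Corollary \ref{numeric} then forces
$$\vartheta(20D)\geq\frac27\Big(\frac{64}3-20.74-o(1)\Big)D\geq0.169\,D$$
for all large $D$. Choosing $D=\lfloor x/20\rfloor$ gives $\vartheta(x)\geq x/120$ for all large $x$. Each prime contributes at most $\log x$ to $\vartheta(x)$, and the theorem follows.
\end{proof}

\begin{corollary}\label{consequences}
The following hold simultaneously on a set of primes of lower density at least $\frac1{120}$.

\smallskip
\noindent
(i) The Fibonacci periods satisfy $k(p^2)=p\,k(p)$.

\noindent
(ii) The number $L_p(1,\chi)$ is a $p$-adic unit.

\noindent
(iii) We have $\displaystyle\sum_{j=1}^{p-1}\frac{(-1)^j}j\binom{2j}j\not\equiv0\pmod p$.
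\end{corollary}
\begin{proof}
Take the primes $p\geq7$ counted by Theorem \ref{main}. The period $k(m)$ is the order of $\rho$ in $\mathbb Z[\rho]/(m)$, so $k(p^2)$ is either $k(p)$ or $p\,k(p)$, and $p\nmid k(p)$. In the first case $\log_p\rho\equiv0\pmod{p^2}$, which contradicts \eqref{logrho}. This proves (i). Part (ii) is contained in the proof of Lemma \ref{constant}. By a theorem of Sun and Tauraso \cite{ST}, the sum in (iii) is congruent to $-5F_{p-\chi(p)}/p$ modulo $p$.
\end{proof}

\begin{remark}
Fix a rational number $c$ and replace $A$ by $A+\frac c2$. Equation \eqref{thetaAB} is unchanged, and the denominator of $c$ affects the sums in \eqref{easy} and Theorem \ref{main} only by $O(D)$. Proposition \ref{cong}(ii) now applies to the primes with $\chi(p)F_{p-\chi(p)}/p\equiv c\pmod p$. Hence the bound of Theorem \ref{main} also holds for the number of primes violating this congruence.
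\end{remark}

\section{Conclusion}

\noindent
Theorem \ref{main} does not decide whether a Wall--Sun--Sun prime exists, and it does not show that such primes have density zero. The constant $\frac1{120}$ reflects only the gap between $\frac{64}3$ and $20.74$, and we have not tried to optimize it.

\smallskip
\noindent
The gap is narrow, and it depends on the smallness of the level. After symmetrizing under $W$, the forms of weight about $p$ occupy only about $\frac p4$ dimensions, while the congruences for $A$ and $B$ hold for about $p$ coefficients. The fundamental unit of any real quadratic field appears in the constant term of a similar Eisenstein series. As the discriminant grows, however, the dimension overtakes the number of coefficients, and Lemma \ref{rows} becomes empty. A further idea seems necessary for the following statement, of which Corollary \ref{consequences}(ii) is the first case.

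\begin{conjecture}
If $\psi$ is the character of a real quadratic field, then $L_p(1,\psi)$ is a $p$-adic unit for a positive proportion of the primes $p$.
\end{conjecture}

\end{document}
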